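\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bz}{\mathbf z}
\newcommand{\one}{\mathbf 1}

\title{Speed, fluctuations and weak repulsion limit for self-avoiding labelled trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weakly self-avoiding branched polymers in dimension one. These are critical Galton--Watson trees with integer labels and increments in $\{-1,0,1\}$, in which every ordered pair of distinct vertices with the same label costs a factor $e^{-\beta}$. For every $\beta>0$, we find the exact asymptotics of the partition function, and we show that a tree with $n$ vertices occupies $v(\beta)n$ labels, up to Gaussian fluctuations.

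We then prove that, as $\beta\to0$, the speed $v(\beta)$ and the free energy are equivalent to constant multiples of $\beta^{3/7}$ and $\beta^{4/7}$. This confirms the Flory prediction for annealed branched polymers in dimension one. Up to an explicit factor the constants do not depend on the model, and they come from an eigenvalue problem for integrated Brownian motion. The proofs rest on the Markov property of the vertical edge profile. We give applications to lattice trees on a thick line and to random quadrangulations.
\end{abstract}

\section{Introduction}
\subsection{Presentation of the main results}

This paper is about random labelled trees whose vertices repel each other. Let $T$ be a critical Galton--Watson tree with integer labels, such that the root has label $0$ and the increments along edges belong to $\{-1,0,1\}$. Write $\Pi$ for its law, $|T|$ for its number of vertices and $n_x$ for the number of vertices with label $x$. Given $\beta>0$, we consider the probability measure
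\begin{equation}\label{model}
Q_n(T)=\frac1{Z_n}\,\Pi(T)\exp\Big(-\beta\sum_{x\in\Z}n_x(n_x-1)\Big)\one_{\{|T|=n\}} .
\end{equation}
This is the analogue for trees of the Domb--Joyce model of a polymer chain. Weakly self-avoiding trees of this kind were introduced by Borgs, Chayes, van der Hofstad and Slade \cite{BCHS}. We are interested in the partition function $Z_n$ and in the \emph{span} $R$ of the tree, which is its number of distinct labels. Without repulsion, $R$ is of order $n^{1/4}$.

For chains, the one-dimensional problem was solved in a series of works. Greven and den Hollander \cite{GdH} proved that the polymer has a speed, and K\"onig \cite{Konig} proved a central limit theorem. Van der Hofstad and den Hollander \cite{HdH} showed that the speed is equivalent to a multiple of $\beta^{1/3}$, and the universality of this law was established in \cite{HdHK}. For branched polymers, precise results are available above dimension $8$ \cite{HS,DS}, and for a continuous model in dimensions $2$ and $3$ \cite{BI}. The Flory theory of annealed branched polymers \cite{GGS,EGRR} predicts a size $\beta^{3/(3d+4)}n^{7/(3d+4)}$ in dimension $d$, that is,
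\[
R\approx\beta^{3/7}n\qquad\text{when }d=1 .
\]
It is easy to see that $R$ is of order $n$, because $\sum_xn_x^2\ge n^2/R$. The existence of a speed, the fluctuations around it and its behaviour as $\beta\to0$ have, to our knowledge, remained open.

The results for chains rely on Knight's description of the local times of simple random walk as a Markov chain. Recently, Metz-Donnadieu \cite{MD} found the counterpart of this description for trees. One must count the oriented edges between two consecutive labels, in both directions, and the resulting \emph{vertical edge profile} is then a Markov chain. We use this idea to develop the one-dimensional theory for trees. Our results are the following.

\begin{itemize}
\item \textbf{Ballistic behaviour.} For every $\beta>0$ we have $Z_n\sim Cne^{-rn}$, and $R$ satisfies a central limit theorem around $vn$ for some $v\in(0,1)$. The root is asymptotically uniform in the interval of labels (\emph{Theorem~\ref{thmA}}).
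\item \textbf{Weak repulsion limit.} If the offspring distribution has an exponential moment, then as $\beta\to0$,
\[
r\sim a_*\,\kappa^{2/7}\beta^{4/7},\qquad v\sim b_*\,\kappa^{-2/7}\beta^{3/7}.
\]
Here $a_*,b_*>0$ are universal, and $\kappa$ is an explicit function of the variances of the offspring and of the displacements (\emph{Theorem~\ref{thmB}}).
\item \textbf{Applications.} We obtain the second term in the growth constant of strictly self-avoiding lattice trees on a thick line (\emph{Corollary~\ref{corLT}}), and the radius of quadrangulations with penalized spheres (\emph{Corollary~\ref{corQ}}).
\end{itemize}
The assumptions are listed in Section~\ref{secmodel}. They cover uniform plane trees and Cayley trees with independent symmetric increments, as well as incomplete binary trees with their natural embedding.

\subsection{Links with integrated Brownian motion and lattice trees}

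Let $B$ be a linear Brownian motion and let $A_t=A_0+\int_0^tB_s\,ds$ with $A_0>0$. The constants above are $a_*=\Lambda(0)$ and $b_*=-\Lambda'(0)$, where
\begin{equation}\label{Lambda}
\Lambda(\mu)=-\lim_{j\to\infty}\frac1j\log\E\Big[\exp\int_0^j\Big(\frac{\mu}{\sqrt{2A_s}}-\sqrt{2A_s}\Big)ds\,;\ \min_{[0,j]}A>0\Big].
\end{equation}
Time stands for the number of vertices below a label, and $\sqrt{2A}$ for the number of vertices at that label. The problem replaces the Sturm--Liouville problem of \cite{HdH}. It is not self-adjoint, and the variational method of \cite{HdH} is not available. We use instead a diffusion approximation on long blocks, in the spirit of \cite{HdHK}. The main difficulty is to show that the profile gains nothing by staying close to $0$, where this approximation fails.

Second-order equations for the profile have appeared before. Chapuy and Marckert \cite{CM} described the profile of binary trees as a conditioned chain of this type, and Le Gall and Perkins \cite{LGP} proved a stochastic differential equation for the local times of super-Brownian motion. Our equation \eqref{sde} has the same noise term as theirs and no drift.

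For lattice trees on $\Z^d$ with edges of range $N$, Penrose \cite{Penrose} showed that the growth constant is $e$ times the degree, with a relative error $O(N^{-2d/7}\log N)$. Kawamoto and Sakai \cite{KS} found the correction for $d>8$. Corollary~\ref{corLT} identifies the correction, of order $N^{-4/7}$, for the block version of the one-dimensional graph. We do not treat Penrose's graph itself, since our method needs increments of size at most one.

\section{Preliminaries}
\subsection{Models and general notations}\label{secmodel}

Under $\Pi$, each vertex independently has $k$ children with probability $\xi(k)$, and the vector of their label increments then follows a given law on $\{-1,0,1\}^k$. The \emph{type} of a vertex is the triple $(\mathsf d,\mathsf s,\mathsf u)$ counting its children with increment $-1$, $0$ and $1$. We assume throughout that:
\begin{itemize}
\item[(H1)] $\xi$ has mean one, and $(\mathsf d,\mathsf s,\mathsf u)$ has the same law as $(\mathsf u,\mathsf s,\mathsf d)$;
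\item[(H2)] the types \emph{leaf} $(0,0,0)$, \emph{up} $(0,0,1)$, \emph{down} $(1,0,0)$ and \emph{fork} $(1,0,1)$ have positive probability.
\end{itemize}
We set $m=\E[\mathsf d]=\E[\mathsf u]$. We let $(\mathsf d_i,\mathsf s_i,\mathsf u_i)_{i\ge1}$ be independent types, with partial sums $(\mathsf D_k,\mathsf S_k,\mathsf U_k)$, and we write $P_k$ for the probability mass function of this triple.

We replace the exponential factor in \eqref{model} by $\prod_x\omega(n_x)$, and we treat two cases at once.
\begin{itemize}
\item In the \emph{soft case}, $\omega(k)=e^{-\beta k(k-1)}$.
\item In the \emph{hard case}, $\xi$ is Poisson, the increments are independent and uniform on $\{-1,0,1\}$, and $\omega(k)=\prod_{0\le j<k}(1-j/N)_+$ for an integer $N\ge2$. We then set $\beta=1/(2N)$.
\end{itemize}
In both cases,
\begin{equation}\label{omega}
\omega(k)\le e^{-\beta k(k-1)},\qquad \log\omega(k)=-\beta k(k-1)+O(\beta^2k^3)\quad\text{if }\beta k\le\tfrac14 .
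\end{equation}
The letters $c,C$ denote positive constants that may change from line to line. We will use twice the following consequence of the Perron--Frobenius theorem: a finite nonnegative matrix $M$ has spectral radius less than $1$ as soon as all diagonal entries of $\sum_jM^j$ are finite.

\subsection{The law of the vertical edge profile}

Let $(D_x,S_x,U_x)$ be the sum of the types of the vertices with label $x$. Sorting vertices according to the label of their parent gives
\begin{equation}\label{balance}
n_x=\one_{\{x=0\}}+U_{x-1}+S_x+D_{x+1},\qquad x\in\Z .
\end{equation}
The next formula is not new: it is a case of the multitype cycle lemma \cite{CL}, and enumerative versions appear in \cite{BMC,BM,DMD}. We include the short proof, which is the excursion argument used in \cite{MD} for binary trees.

\begin{proposition}\label{propprofile}
Fix an array $(n_x,D_x,S_x,U_x)_{x\in\Z}$ of nonnegative integers satisfying \eqref{balance}. Suppose that it vanishes outside an interval $[x_-,x_+]\ni0$ and that $n_x\ge1$ on this interval. Its probability under $\Pi$ is
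\[
\frac1{n_0}\ \prod_{x=1}^{x_+}\frac{U_{x-1}}{n_x}\ \prod_{x=x_-}^{-1}\frac{D_{x+1}}{n_x}\ \prod_{x=x_-}^{x_+}P_{n_x}(D_x,S_x,U_x).
\]
\end{proposition}

\begin{proof}
An \emph{excursion from level $x$} is a labelled Galton--Watson tree rooted at label $x$, in which the vertices of label $x-1$ are turned into leaves. We call these leaves its returns. Consider $p\ge1$ independent excursions from level $x$. To each vertex of label $x$, attach its vector of increments and the excursions from level $x+1$ rooted at its children of label $x+1$.

The vertices of label $x$ form a forest of $p$ trees, if we declare the offspring of a vertex to be its children of label $x$ and the returns of its excursions. By the branching property, the attached data, read in depth-first order, form an i.i.d.\ sequence stopped when the \L ukasiewicz walk of the forest hits $-p$. We apply the cycle lemma \cite[Section 6.1]{Pitman}. The probability that the forest has $k$ vertices, and that a given symmetric condition on their data holds, is $p/k$ times the probability that $k$ independent data satisfy the condition and have $k-p$ offspring in total.

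Given that $k$ independent types sum to $(D_x,S_x,U_x)$, the $U_x$ attached excursions are independent, and the total offspring is $S_x+D_{x+1}$. Hence the probability that $p=U_{x-1}$ excursions from level $x$ produce the given array at labels $\ge x$ equals
\[
\frac{U_{x-1}}{n_x}P_{n_x}(D_x,S_x,U_x)
\]
times the same probability for $U_x$ excursions from level $x+1$. Negative labels are symmetric. At level $0$ the argument applies with $p=1$, attaching excursions on both sides. The formula follows by induction.
\end{proof}

\subsection{The transfer kernel}

For $x\ge1$, the \emph{state} at level $x$ is $(p,q)=(U_{x-1},D_x)$. It belongs to $\cS=\{p\ge1,\ q\ge0\}$ until it is absorbed at $\dagger=(0,0)$. For $\alpha=(p,q)\in\cS$ and $\alpha'=(p',q')\in\cS\cup\{\dagger\}$, define
\begin{equation}\label{kernel}
K(\alpha,\alpha')=e^{h}\sum_{k\ge p}z^k\omega(k)\,\frac pk\,\PP\big(\mathsf D_k=q,\ \mathsf U_k=p',\ k-\mathsf S_k=p+q'\big).
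\end{equation}
The variable $z$ counts vertices and $e^h$ counts levels. By \eqref{omega},
\begin{equation}\label{summable}
\sum_{\alpha,\alpha'}|K(\alpha,\alpha')|\le|e^h|\sum_{k\ge1}k|z|^k\omega(k)<\infty .
\end{equation}
The weight of a path of states is the product of the entries of $K$ along it. Let $g_h(\alpha)$ be the total weight of the paths from $\alpha$ to $\dagger$, with $g_h(\dagger)=1$. Proposition~\ref{propprofile} and (H1) give
\begin{equation}\label{G}
G:=\sum_T\Pi(T)\,z^{|T|}e^{h_-|x_-|+h_+x_+}\prod_x\omega(n_x)=\sum_{\alpha,\alpha'\in\cS\cup\{\dagger\}}J(\alpha,\alpha')\,g_{h_-}(\alpha)\,g_{h_+}(\alpha'),
\end{equation}
where $x_-$ and $x_+$ are the extreme labels and
\[
J(\alpha,\alpha')=\sum_{k\ge1}\frac{z^k\omega(k)}k\,\PP\big(\mathsf D_k=p,\ \mathsf U_k=p',\ k-\mathsf S_k=1+q+q'\big).
\]
The entries of $J$ are also absolutely summable for every $z$.

Put $o=(1,0)$. In the soft case, $K$ is irreducible on $\cS$ for $z>0$ and real $h$. Indeed, (H2) allows the transitions
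\[
o\to(p,p)\to(p,q)\to(1,q+1)\to(q+1,q)\to o .
\]
They use successively: $p$ ups and a leaf; $p$ forks and $q$ leaves; $q$ downs, an up and $p$ leaves; $q+1$ forks; $q$ downs and an up. In the hard case, only the states of $\cS_N=\{1\le p\le N,\ 0\le q<N\}$ contribute to \eqref{G}. All types have positive probability, so $o\to(p,q)\to o$ is allowed, with $k=q+1$ and then $k=p$. Thus $K$ is irreducible on $\cS_N$.

Finally, let $K_0$ be the kernel \eqref{kernel} with $z=1$, $h=0$ and $\omega\equiv1$. Let $f(\alpha)>0$ be the probability that $p$ excursions have $q$ returns in total. The proof of Proposition~\ref{propprofile} shows that $K_0(\alpha,\alpha')f(\alpha')/f(\alpha)$, with $f(\dagger)=1$, is the transition kernel of the Markov chain of \cite{MD}. Excursions are finite, so this chain is absorbed almost surely from every state. Therefore
\begin{equation}\label{transient}
\sum_{j\ge0}K_0^j(\alpha,\alpha)<\infty\qquad\text{for every }\alpha\in\cS .
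\end{equation}

\section{Ballistic behaviour}

\begin{theorem}[Speed and fluctuations]\label{thmA}
In both the soft and the hard case, there are constants $r\in\R$, $v\in(0,1)$ and $C,\varsigma>0$ such that $Z_n\sim Cne^{-rn}$ and, under $Q_n$,
\[
\frac{R-vn}{\sqrt n}\xrightarrow{(d)}\mathcal N(0,\varsigma^2),\qquad
\frac1n(x_-,x_+)\xrightarrow{(d)}v\,(\mathcal U-1,\mathcal U),
\]
where $\mathcal U$ is uniform on $[0,1]$.
\end{theorem}

We start with a renewal decomposition at the state $o$. In the hard case, read $\cS_N$ for $\cS$ in this section. Consider the paths from $\alpha\in\cS$ stopped at their first visit to $\{o,\dagger\}$ at a positive time. Let $g^o(\alpha)$ and $g^\dagger(\alpha)$ be the total weights of those ending at $o$ and at $\dagger$. Put
\[
\Phi(z,h)=g^o(o),\qquad z_c=\sup\{z>0:\Phi(z,0)\le1\}.
\]
The loop at $o$ made of one up shows that $z_c<\infty$, and \eqref{summable} shows that $z_c>0$.

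\begin{lemma}\label{lemgap}
There is $\delta>0$ such that the series $g^o(\alpha)$ and $g^\dagger(\alpha)$ converge absolutely, with a bound uniform in $\alpha$, for $|z|\le z_c+\delta$ and $|h|\le\delta$. In particular, $\Phi(z_c,0)=1$.
\end{lemma}

\begin{proof}
By \eqref{summable}, there is a finite set $\mathcal B\ni o$ outside which the row sums of $|K|$ are at most $1/2$, for all $|z|\le z_c+1$ and $|h|\le1$. In this domain, the paths from $\alpha$ stopped at their next visit to $\mathcal B\cup\{\dagger\}$ have a bounded total weight, and the series converge uniformly. Let $M(z,h)$ be the matrix of these weights between the states of $\mathcal B\setminus\{o\}$.

Monotone convergence gives $\Phi(z_c,0)\le1$. Fix $\alpha\in\mathcal B\setminus\{o\}$, and choose shortest paths of positive weight from $o$ to $\alpha$ and from $\alpha$ to $o$. Inserting between them a loop at $\alpha$ that avoids $o$, we get
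\[
c\sum_jM(z_c,0)^j(\alpha,\alpha)\le\Phi(z_c,0)\le1 .
\]
So $M(z_c,0)$ has spectral radius less than $1$. By continuity, the same holds for $M(z_c+\delta,\delta)$ if $\delta$ is small. Splitting paths at their visits to $\mathcal B$ proves the first assertion. The second one follows from the continuity of $\Phi$ at $z_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We have $g_h(\alpha)=g^\dagger(\alpha)+g^o(\alpha)g^\dagger(o)/(1-\Phi(z,h))$. The series $\Phi(\cdot,0)$ has nonnegative coefficients, and the coefficient of $z$ is positive. Hence $z_c$ is the only zero of $1-\Phi(\cdot,0)$ in the disc $|z|\le z_c$, and it is simple. After decreasing $\delta$, for small complex $h$ the function $1-\Phi(\cdot,h)$ has a unique zero $e^{\rho(h)}$ in the disc $|z|\le z_c+\delta$, with $\rho$ analytic and $e^{\rho(0)}=z_c$. By \eqref{G} and Lemma~\ref{lemgap},
\[
G=\frac{H(z,h_-,h_+)}{(1-ze^{-\rho(h_-)})(1-ze^{-\rho(h_+)})},
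\]
where $H$ is analytic and bounded for $|z|\le z_c+\delta$ and small $h_\pm$. Moreover $H(z_c,0,0)>0$, because $J(o,o)$ and $g^\dagger(o)$ are positive. Write $H=\sum_jH_j(h_-,h_+)z^j$, so that $|H_j|\le C(z_c+\delta)^{-j}$. Then
\begin{equation}\label{coef}
[z^n]G=\sum_{j=0}^nH_j(h_-,h_+)\sum_{l=0}^{n-j}e^{-l\rho(h_-)-(n-j-l)\rho(h_+)} .
\end{equation}
Set $r=\rho(0)$, $v=-\rho'(0)$ and $\varsigma^2=-\rho''(0)$. We apply dominated convergence to \eqref{coef} three times.
\begin{itemize}
\item With $h_\pm=0$, we get $Z_n\sim H(z_c,0,0)\,ne^{-rn}$.
\item With $h_\pm=it/\sqrt n$, we get $[z^n]G/Z_n\sim e^{itv\sqrt n-\varsigma^2t^2/2}$.
\item With $h_\pm=it_\pm/n$, we get $[z^n]G/Z_n\to\int_0^1e^{iv((1-u)t_-+ut_+)}du$.
\end{itemize}
Since $R=|x_-|+x_++1$, the two convergences in distribution follow.

It remains to check that $v\in(0,1)$ and $\varsigma>0$. The terms of $\Phi(z_c,0)=1$ define a random loop, with $\mathsf m$ vertices and $\mathsf l\le\mathsf m$ levels. Differentiating $\Phi(e^{\rho(h)},h)=1$ gives
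\[
v=\E[\mathsf l]/\E[\mathsf m],\qquad\varsigma^2=\E[(\mathsf l-v\mathsf m)^2]/\E[\mathsf m].
\]
The pair $(\mathsf m,\mathsf l)$ takes the value $(1,1)$ with positive probability. It also takes the value $(3,2)$, through the loop $o\to(1,1)\to o$ made of an up and a leaf, then a fork. This completes the proof.
\end{proof}

\section{The continuous model}
\subsection{An eigenvalue problem for integrated Brownian motion}

Under $\E_\bz$, the pair $(A,B)$ of the introduction starts from $\bz\in\R^2$. Let $\tau=\inf\{t>0:A_t\le0\}$ and $\Omega=(0,\infty)\times\R$. For $\bz\in\overline\Omega$, set
\[
\cT^\mu_t\varphi(\bz)=\E_\bz\Big[\exp\Big(\int_0^t\Big(\frac\mu{\sqrt{2A_s}}-\sqrt{2A_s}\Big)ds\Big)\varphi(A_t,B_t)\,;\ t<\tau\Big].
\]
The variable $A_s$ is Gaussian with variance $s^3/3$, so $\E_\bz\int_0^\varepsilon|A_s|^{-1/2}ds\le C\varepsilon^{1/4}$ for all $\bz$. Khas'minskii's lemma (expand the exponential and use the Markov property) then gives
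\begin{equation}\label{kato}
\sup_{\bz\in\R^2}\E_\bz\exp\Big(b\int_0^1|A_s|^{-1/2}ds\Big)<\infty\qquad\text{for every }b>0 .
\end{equation}

\begin{proposition}\label{propeig}
The limit \eqref{Lambda} exists and defines a real-analytic function of $\mu\in\R$, with $a_*=\Lambda(0)>0$ and $b_*=-\Lambda'(0)>0$. Moreover, for every $\mu$:
\begin{itemize}
\item[(i)] $\sup_{\bz\in\overline\Omega}\cT^\mu_j1(\bz)\le Ce^{-\Lambda(\mu)j}$ for all integers $j\ge0$;
\item[(ii)] if $\chi\ge0$ is continuous, nonzero and compactly supported in $\Omega$, and if $a>\Lambda(\mu)$, then $e^{aj}\cT_j^\mu\chi\to\infty$ uniformly on the support of $\chi$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $A_s=A_0+sB_0+A^0_s$, where $A^0$ starts from the origin. By homogeneity, $\int_0^1|A_0+sB_0|^{1/2}ds\ge c|\bz|^{1/2}$. Hence
\[
\int_0^1|A_s|^{1/2}ds\ge c|\bz|^{1/2}-\max_{[0,1]}|A^0|^{1/2}.
\]
Together with \eqref{kato}, this shows that the exponential weight in $\cT_1^\mu$ has $L^2(\PP_\bz)$ norm at most $Ce^{-c|\bz|^{1/2}}$, locally uniformly in $\mu\in\mathbb C$. The density of $(A_1,B_1)$ is bounded, so the Cauchy--Schwarz inequality gives
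\begin{equation}\label{HS}
|\cT_1^\mu\varphi(\bz)|\le Ce^{-c|\bz|^{1/2}}\min\big(\|\varphi\|_{L^2(\Omega)},\|\varphi\|_\infty\big),\qquad\bz\in\overline\Omega .
\end{equation}
Thus $\cT_1^\mu$ is a Hilbert--Schmidt operator on $L^2(\Omega)$, and it is an entire function of $\mu$. For real $\mu$ its kernel is positive on $\Omega\times\Omega$. Indeed, the Gaussian bridge between two points of $\Omega$ has full support among the $C^1$ paths with these boundary values, so it stays in $\Omega$ with positive probability.

We apply Jentzsch's theorem \cite[Theorem V.6.6]{Schaefer}. The spectral radius of such an operator is a positive and algebraically simple eigenvalue, its left and right eigenfunctions are positive, and the rest of the spectrum has smaller modulus. We call this eigenvalue $e^{-\Lambda(\mu)}$, and we let $\varphi_\mu$ be the right eigenfunction. Being simple and isolated, the eigenvalue is analytic in $\mu$.

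By \eqref{HS}, $\cT_1^\mu1\in L^2$ and $\cT_1^\mu$ maps $L^2$ into bounded functions. Writing $\cT_j^\mu1=\cT_1^\mu\cT_{j-2}^\mu\cT_1^\mu1$ gives (i). In the same way, $e^{\Lambda(\mu)j}\cT_j^\mu\chi$ converges uniformly on $\Omega$ to a positive multiple of the everywhere positive function $\cT_1^\mu\varphi_\mu$. Each $\cT_j^\mu\chi$ is lower semicontinuous by Fatou's lemma, so the limit is too. It is therefore bounded below on compact sets, which gives (ii). Formula \eqref{Lambda} follows from (i) and from this convergence.

The function $\varphi_0$ is integrable by \eqref{HS}, and Lebesgue measure is invariant for $(A,B)$. Hence $\int\cT_1^0\varphi_0<\int\varphi_0$, which means that $a_*>0$. By \eqref{Lambda} and H\"older's inequality, $\Lambda$ is nonincreasing and concave. If $\Lambda'(0)$ vanished, $\Lambda$ would be constant on $(-\infty,0]$. But $\Lambda(\mu)\ge2\sqrt{|\mu|}$ for $\mu<0$, since $y+|\mu|/y\ge2\sqrt{|\mu|}$ for $y>0$. Thus $b_*>0$.
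\end{proof}

\subsection{Passing from mass to levels}

When the profile is indexed by the labels, its limit will solve
\begin{equation}\label{sde}
dL_x=Y_x\,dx,\qquad dY_x=\sqrt{\max(L_x,0)}\,dW_x,
\end{equation}
where $W$ is a Brownian motion. We write $\zeta_\infty=\inf\{x>0:L_x\le0\}$ and $M_x=\int_0^xL_y\,dy$.

\begin{lemma}\label{lemtime}
Let $(L,Y)$ be a weak solution of \eqref{sde} with $L_0\ge0$ and $(L_0,Y_0)\ne(0,0)$. Then $\zeta_\infty<\infty$ and $Y_{\zeta_\infty}<0$ almost surely. There is a pair $(A,B)$ such that $M_{\zeta_\infty}=\tau$ and, for $x\le\zeta_\infty$,
\[
(L_x^2/2,\,Y_x)=(A_{M_x},B_{M_x}),\qquad x=\int_0^{M_x}\frac{ds}{\sqrt{2A_s}} .
\]
Moreover, if $a<\Lambda(\mu)$ then, uniformly over all such solutions,
\begin{equation}\label{decay}
\E\Big[\exp\int_0^x(\mu+aL_y-L_y^2)\,dy\,;\ x<\zeta_\infty\Big]\xrightarrow[x\to\infty]{}0 .
\end{equation}
\end{lemma}

\begin{proof}
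The case $L_0=0$, $Y_0<0$ is trivial. Otherwise, the Dambis--Dubins--Schwarz theorem gives $Y_x=B_{M_x}$ up to time $\zeta_\infty$. Then $d(L^2/2)=B_M\,dM$, which proves both identities. It is classical \cite{McKean} that $\tau<\infty$ and that $(A,B)$ does not hit the origin, so $B_\tau<0$. By \eqref{kato} we have $\int_0^\tau A_s^{-1/2}ds<\infty$. Hence $\zeta_\infty<\infty$, $M_{\zeta_\infty}=\tau$ and $Y_{\zeta_\infty}<0$.

Choose $\mu'>\mu$ with $a<\Lambda(\mu')$. On the event $\{x<\zeta_\infty,\ j\le M_x<j+1\}$, we have $j<\tau$ and the exponential in \eqref{decay} is at most
\[
e^{-(\mu'-\mu)x}\,e^{aj+|a|}\exp\Big(\int_0^j\Big(\frac{\mu'}{\sqrt{2A_s}}-\sqrt{2A_s}\Big)ds+|\mu'|\int_j^{j+1}\frac{ds}{\sqrt{2|A_s|}}\Big).
\]
Use the Markov property at time $j$, then \eqref{kato} and Proposition~\ref{propeig}(i). The expectation in \eqref{decay} is at most $Ce^{-(\mu'-\mu)x}\sum_je^{(a-\Lambda(\mu'))j}$, which tends to $0$.
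\end{proof}

\section{The weak repulsion limit}
\subsection{Statement of the result}

In this section, we assume in addition that $\xi$ has an exponential moment. We write $\sigma^2$ for its variance and set $\kappa=\sigma/m$. Note that $2m$ is the variance of an increment when the increments are i.i.d.

\begin{theorem}[Weak repulsion]\label{thmB}
In both the soft and the hard case, the constants of Theorem~\ref{thmA} satisfy
\[
r\sim a_*\,\kappa^{2/7}\beta^{4/7},\qquad v\sim b_*\,\kappa^{-2/7}\beta^{3/7}\qquad\text{as }\beta\to0 .
\]
\end{theorem}

The relevant number of levels is $\lambda=(\kappa^4\beta)^{-1/7}$. On this scale, a level contains about $\kappa^2\lambda^3$ vertices. For real $h$, put $\rho(h)=\sup\{y:\Phi(e^y,h)\le1\}$. Near $0$, this agrees with the function $\rho$ of Section~3.

\begin{proposition}\label{propconv}
For every $\mu\in\R$, we have $\kappa^2\lambda^4\rho(\mu/\lambda)\to\Lambda(\mu)$ as $\beta\to0$.
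\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The set $\{(y,h):\Phi(e^y,h)\le1\}$ is convex, so $\rho$ is concave. Since $\Lambda$ is differentiable, the convergence in Proposition~\ref{propconv} extends to the derivatives at $0$. Therefore $\kappa^2\lambda^4r\to a_*$ and $\kappa^2\lambda^3v\to b_*$. Substituting the value of $\lambda$ gives the result.
\end{proof}

\subsection{An auxiliary Markov chain}

The transition kernel of the edge profile involves the function $f$, which is not explicit in general. We use another conjugation of $K$. For $\alpha,\alpha'\in\cS$, exchangeability gives
\begin{equation}\label{Khat}
\hat K(\alpha,\alpha'):=\frac{p'}pK(\alpha,\alpha')=e^h\sum_{k\ge1}z^k\omega(k)\,\E\big[\mathsf u_1\,;\ \mathsf D_k=q,\ \mathsf U_k=p',\ k-\mathsf S_k=p+q'\big].
\end{equation}
For $q\ge0$, set $w(q)=\sum_{k\ge1}\E[\mathsf u_1;\mathsf D_k=q]$, which is positive by (H2). Let $\mathbf P_q$ be the law of an integer $k$ and a sequence of $k$ types obtained by normalizing this sum.

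The \emph{auxiliary chain} moves from $(p,q)$ as follows. Sample $\mathbf P_q$, and go to $p'=\mathsf U_k$ and $q'=k-\mathsf S_k-p$. We always have $p'\ge1$, and the chain dies if $q'<0$. We write $\mathbf E_\alpha$ for the expectation when it starts from $\alpha$, $\zeta=\inf\{j:q_j<0\}$ for its lifetime, and $k_j$ for the integer sampled at step $j$. Then \eqref{Khat} reads
\begin{equation}\label{FK}
\hat K^j\varphi(\alpha)=\mathbf E_\alpha\big[\Gamma_j\cW_j\,\varphi(\alpha_j);\ j<\zeta\big],\qquad
\Gamma_j=\prod_{i<j}w(q_i),\quad\cW_j=\prod_{i<j}e^hz^{k_i}\omega(k_i).
\end{equation}
The chain does not depend on $\beta$. In terms of the flux $F=q-p$, one step is
\begin{equation}\label{step}
F'=F+X,\qquad q'=q+F+X',\qquad k=q/m+X'',
\end{equation}
where $(X,X',X'')$ is the sum over the $k$ sampled types of the vector
\[
\Xi=(1-\mathsf d-\mathsf s-\mathsf u,\ \ 1-\mathsf s-2\mathsf d,\ \ 1-\mathsf d/m).
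\]
This vector is centred by (H1).

\begin{lemma}\label{lemmom}
We have $w(q)=1+O(e^{-cq})$. Under $\mathbf P_q$, the variables $X,X',X''$ have means $O(1)$ and fourth moments $O(1+q^2)$, and $X$ has variance $\sigma^2q/m+O(1)$. Moreover, $\mathbf P_q(k\ge p)\le Ce^{Cq-cp}$.
\end{lemma}

\begin{proof}
For $t\in\mathbb C^3$ and $y\in\mathbb C$ small enough,
\[
\sum_{q\ge0}y^q\,w(q)\,\mathbf E_q\big[e^{t\cdot(X,X',X'')}\big]=\frac{\E[\mathsf u\,y^{\mathsf d}e^{t\cdot\Xi}]}{1-\E[y^{\mathsf d}e^{t\cdot\Xi}]} .
\]
For $t=0$, the only zero of the denominator in the closed unit disc is $y=1$, by (H2), and it is simple. So there is $\delta>0$ such that, for small $t$, the denominator has a single zero $e^{-\psi(t)}$ in the disc $|y|\le1+\delta$. The residue theorem gives, uniformly in small $t$,
\[
w(q)\,\mathbf E_q\big[e^{t\cdot(X,X',X'')}\big]=C(t)e^{q\psi(t)}+O((1+\delta)^{-q}),
\]
where $C$ and $\psi$ are analytic and $C(0)=\E[\mathsf u]/\E[\mathsf d]=1$. Since $\Xi$ is centred, $\psi(t)=\E[(t\cdot\Xi)^2]/(2m)+O(|t|^3)$. Taking $t=0$ gives the estimate on $w$. By Cauchy's formula, each cumulant is $q$ times the corresponding derivative of $\psi$ at $0$, up to $O(1)$. This gives the moment bounds. The last claim is Chernoff's bound.
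\end{proof}

It is convenient to continue the chain after its death, by setting $X=X'=k=0$ whenever $q<0$. For $\ell,\theta\ge1$, we define the rescaled processes
\[
L^\ell_x=\frac{q_{\lfloor\ell x\rfloor}}{\theta m\kappa^2\ell^3},\qquad Y^\ell_x=\frac{F_{\lfloor\ell x\rfloor}}{\theta m\kappa^2\ell^2},\qquad\nu^\ell_x=\frac{k_{\lfloor\ell x\rfloor}}{\theta\kappa^2\ell^3}.
\]

\begin{lemma}\label{lemdiff}
Let $\ell\to\infty$ along a sequence, with either $\theta=1$ or $\theta\to\infty$. Suppose that the chain starts in $\cS$ and that $(L_0^\ell,Y_0^\ell)\to(L_0,Y_0)\ne(0,0)$. Along a subsequence, and in a suitable coupling, $(L^\ell,Y^\ell,\nu^\ell)$ converges almost surely and locally uniformly to $(L,Y,\max(L,0))$.
\begin{itemize}
\item[(i)] If $\theta\to\infty$, then $L_x=L_0+xY_0$.
\item[(ii)] If $\theta=1$, then $(L,Y)$ solves \eqref{sde} and $\zeta/\ell\to\zeta_\infty$. On the event $\{x<\zeta_\infty\}$, we also have $\max_{j\le\ell x}|\Gamma_j-1|\to0$.
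\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $(L^\ell,Y^\ell)$ lies in a bounded set. By \eqref{step} and Lemma~\ref{lemmom}, the conditional moments of one step are as follows.
\begin{itemize}
\item The increment of $Y^\ell$ has mean $O(\ell^{-2})$, fourth moment $O(\ell^{-2})$, and second moment $\max(L^\ell,0)/(\theta\ell)+O(\ell^{-4})$.
\item The increment of $L^\ell$ is $Y^\ell/\ell$, plus a term whose mean and second moment are $O(\ell^{-3})$.
\item The difference $\nu^\ell-\max(L^\ell,0)$ has fourth moment $O(\ell^{-6})$.
\end{itemize}
The limiting coefficients are continuous and grow at most linearly. The standard diffusion approximation argument \cite[Section 7.4]{EK} therefore gives tightness. It also shows that every limit point is continuous and solves \eqref{sde}, without its noise term if $\theta\to\infty$. We use Skorokhod's representation for the coupling.

Let $\theta=1$. By Lemma~\ref{lemtime}, $L$ is negative just after $\zeta_\infty$, so $\limsup\zeta/\ell\le\zeta_\infty$. If $x<\zeta_\infty$, then $\max(L,Y)$ is bounded below by a positive number on $[0,x]$. Now $q_j-F_j=p_j\ge1$ for all $j\le\zeta$. Hence, for large $\ell$, we have $q_j\ge\varepsilon\ell^2$ for all $j\le\min(\ell x,\zeta)$, with a random $\varepsilon>0$. This forces $\zeta>\ell x$. It also gives $\Gamma_j=1+O(\ell e^{-c\varepsilon\ell^2})$ for $j\le\ell x$.
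\end{proof}

\subsection{The chain near the origin}

Lemma~\ref{lemdiff} says nothing about starting points that converge to the origin. Moreover, $w(q)$ may exceed $1$ for small $q$, which could pin the chain there. The next two lemmas deal with these issues. We measure the size of a state by $|\alpha|=1+q^{1/3}+|F|^{1/2}$.

\begin{lemma}\label{lemlife}
For every $\varepsilon>0$ there is $b$ such that $\mathbf P_\alpha(\zeta>b|\alpha|)\le\varepsilon$ for all $\alpha\in\cS$. Consequently, for every $\ell\ge1$ and every starting state, the expected number of visits to $\{|\alpha|\le\ell\}$ before $\zeta$ is at most $C\ell$.
\end{lemma}

\begin{proof}
Along any sequence of states with $|\alpha|\to\infty$, we may apply Lemma~\ref{lemdiff}(ii) with $\ell=|\alpha|$, after extracting a subsequence. Then $\zeta/|\alpha|$ converges in law to a finite variable. So for every $\varepsilon$, the first bound holds for some $b$ and all states outside a finite set.

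Every state can die within four steps. Indeed, one up followed by $q$ forks sends $(p,q)$ to $(q+1,q+1-p)$, and at most three such moves kill any state other than $o$. From $o$, an up and a leaf lead to $(1,1)$. It follows that $\inf_\alpha\mathbf P_\alpha(\zeta\le b|\alpha|)>0$ for some $b$. Hence $\zeta<\infty$ almost surely from every state, and we can increase $b$ to cover the finite set.

For the second claim, note that after each visit to $\{|\alpha|\le\ell\}$ the chain dies within $C\ell$ steps with probability at least $1/2$.
\end{proof}

\begin{lemma}\label{lempin}
There is $\eta>0$ such that $\sup_{\alpha\in\cS}\sup_{j\ge0}\mathbf E_\alpha[\Gamma_j^{1+\eta};\,j<\zeta]<\infty$.
\end{lemma}

\begin{proof}
Let $\mathsf P$ be the substochastic kernel of the chain on $\cS$. For $\eta\in[0,1]$, set
\[
\mathsf P_\eta(\alpha,\cdot)=w(q)^{1+\eta}\,\mathsf P(\alpha,\cdot),\qquad\Delta(\alpha,\cdot)=\big(\max(w(q),1)^2-1\big)\mathsf P(\alpha,\cdot).
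\]
Then $\mathsf P_\eta\le\mathsf P+\Delta$, and we must bound $\mathsf P_\eta^j1$. Surviving one step requires $k\ge p$, so Lemma~\ref{lemmom} gives
\[
\Delta1(\alpha)\le Ce^{-cq}\min(1,Ce^{Cq-cp})\le Ce^{-c|\alpha|}.
\]
For a finite set $\mathcal B$, we use a prime for kernels whose rows indexed by $\mathcal B$ have been set to zero. By Lemma~\ref{lemlife}, we can choose $\mathcal B=\{|\alpha|\le\ell_0\}$ so large that $\sum_j\mathsf P'^{\,j}\Delta'1\le1/2$. We also have $\mathsf P'^{\,j}1\le1$ and $\sum_j\mathsf P'^{\,j}\one_{\mathcal B}\le1$, the last sum being a hitting probability. Expanding according to the number of factors $\Delta'$, we obtain
\begin{equation}\label{avoid}
(\mathsf P'+\Delta')^j1\le2\quad\text{for all }j,\qquad\sum_{j\ge0}(\mathsf P'+\Delta')^j\one_{\mathcal B}\le2 .
\end{equation}

Let $M_\eta$ be the restriction of $\mathsf P_\eta\sum_j(\mathsf P_\eta')^j$ to $\mathcal B\times\mathcal B$. It records the weights of the paths between successive visits to $\mathcal B$. By \eqref{avoid} and dominated convergence, it is finite and continuous in $\eta$. By \eqref{Khat}, the kernel $\mathsf P_0$ is conjugate to $K_0$. Thus \eqref{transient} gives
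\[
\sum_jM_0^j(\alpha,\alpha)=\sum_jK_0^j(\alpha,\alpha)<\infty,\qquad\alpha\in\mathcal B .
\]
So $M_0$ has spectral radius less than $1$, and so does $M_\eta$ for some $\eta>0$. Now split a path of length $j$ at its first and last visits to $\mathcal B$. The middle part is controlled by $\sum_iM_\eta^i$. The two other parts, and the paths that avoid $\mathcal B$, are controlled by \eqref{avoid}. This bounds $\mathsf P_\eta^j1$ uniformly.
\end{proof}

\subsection{Convergence of the free energy}

It remains to prove Proposition~\ref{propconv}. Fix $a,\mu\in\R$ and take $z=\exp(a/(\kappa^2\lambda^4))$ and $h=\mu/\lambda$. With $\nu=k/(\kappa^2\lambda^3)$, the bounds \eqref{omega} give
\begin{equation}\label{weight}
\lambda\log\big(e^hz^k\omega(k)\big)\le\mu+(a+\kappa^{-2}\lambda^{-3})\nu-\nu^2 ,
\end{equation}
and the left side equals $\mu+a\nu-\nu^2+o(1)$ uniformly for bounded $\nu$. In particular, $\cW_j\le e^{Cj/\lambda}$. We also recall the renewal identity
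\begin{equation}\label{renewal}
\sum_{j\ge0}\hat K^j(o,o)=\sum_{j\ge0}\Phi(z,h)^j .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{propconv}]
\emph{Lower bound on $\rho$.} Assume that $a<\Lambda(\mu)$. By \eqref{FK} and Lemma~\ref{lempin}, there is $C_1$ such that $\hat K^j1\le C_1$ for all $j\le\lambda+1$ and all small $\beta$. Choose $x_0>1$ such that the expectation in \eqref{decay} is at most $1/(2C_1)$ for all $x\ge x_0-1$. We claim that
\begin{equation}\label{claim}
\limsup_{\beta\to0}\ \sup_{\alpha\in\cS}\hat K^{\lfloor\lambda x_0\rfloor}1(\alpha)\le\frac12 .
\end{equation}
Take a sequence $\beta\to0$ and arbitrary starting states $\alpha$, and rescale with $\ell=\lambda$ and $\theta=1$. By Lemma~\ref{lempin}, the variables $\Gamma_j\cW_j\one_{\{j<\zeta\}}$ with $j\le\lambda x_0$ are uniformly integrable. After extracting a subsequence, we are in one of three cases.

\begin{enumerate}
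\item \emph{The rescaled starting points tend to the origin.} Then $|\alpha|/\lambda\to0$. By Lemma~\ref{lemlife}, the probability of surviving $\lfloor\lambda x_0\rfloor$ steps tends to $0$. Hence $\hat K^{\lfloor\lambda x_0\rfloor}1(\alpha)\to0$.

\item \emph{They tend to infinity.} Let $\theta$ be their norm and apply Lemma~\ref{lemdiff}(i). If $L_0+xY_0$ takes a negative value on $[0,x_0]$, the survival probability tends to $0$. Otherwise $\int_0^{x_0}L_x^2\,dx>0$. Then \eqref{weight} shows that $\log\cW_{\lfloor\lambda x_0\rfloor}\le-c\theta^2$ with probability tending to one. In both situations, $\hat K^{\lfloor\lambda x_0\rfloor}1(\alpha)\to0$.

\item \emph{They tend to a point other than the origin.} Apply Lemma~\ref{lemdiff}(ii), and choose $x_1\in[x_0-1,x_0]$ which is not an atom of $\zeta_\infty$. Then $\hat K^{\lfloor\lambda x_1\rfloor}1(\alpha)$ converges to the expectation in \eqref{decay} at $x=x_1$, which is at most $1/(2C_1)$. Finally, $\hat K^{\lfloor\lambda x_0\rfloor}1\le C_1\hat K^{\lfloor\lambda x_1\rfloor}1$.
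\end{enumerate}
This proves \eqref{claim}. For small $\beta$, the series \eqref{renewal} therefore converges, so $\Phi(z,h)<1$. In other words, $\kappa^2\lambda^4\rho(\mu/\lambda)\ge a$.

\medskip
\emph{Upper bound on $\rho$.} Assume that $a>\Lambda(\mu)$. Fix $\chi$ as in Proposition~\ref{propeig}(ii), with $\chi\le1$, and an integer $t\ge1$ such that $e^{at}\cT_t^\mu\chi\ge2$ on the support of $\chi$. For a state $\alpha$, let $\bz(\alpha)=(L^2/2,Y)$, where $(L,Y)$ is its rescaled value with $\ell=\lambda$ and $\theta=1$. Let $\mathcal B_\beta$ be the set of states such that $\bz(\alpha)$ lies in the support of $\chi$. For small $\beta$ this set is finite and nonempty, and in the hard case it is contained in $\cS_N$. Define
\[
\mathsf j=\inf\Big\{j:\sum_{i<j}k_i\ge t\kappa^2\lambda^4\Big\},\qquad
\Psi(\alpha)=\mathbf E_\alpha\big[\Gamma_{\mathsf j}\cW_{\mathsf j}\,\chi(\bz(\alpha_{\mathsf j}));\ \mathsf j<\zeta\big].
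\]
Consider states $\alpha\in\mathcal B_\beta$ with $\bz(\alpha)\to\bz$, and use the coupling of Lemma~\ref{lemdiff}(ii). On the event $\{M_{\zeta_\infty}>t\}$, the ratio $\mathsf j/\lambda$ converges to the unique $x<\zeta_\infty$ such that $M_x=t$. On this event we also have $\Gamma_{\mathsf j}\to1$ and
\[
\log\cW_{\mathsf j}\longrightarrow\mu x+at-\int_0^xL_y^2\,dy=at+\int_0^t\Big(\frac\mu{\sqrt{2A_s}}-\sqrt{2A_s}\Big)ds,
\]
by Lemma~\ref{lemtime}. Fatou's lemma gives $\liminf\Psi(\alpha)\ge e^{at}\cT_t^\mu\chi(\bz)\ge2$. By compactness, $\Psi\ge3/2$ on $\mathcal B_\beta$ for all small $\beta$.

Iterating with the strong Markov property, we get $\sum_j\hat K^j\one_{\mathcal B_\beta}(\alpha)\ge(3/2)^i$ for every $i$ and every $\alpha\in\mathcal B_\beta$. Since $\mathcal B_\beta$ is finite and the kernel is irreducible, the series \eqref{renewal} diverges. Hence $\Phi(z,h)\ge1$. As $\Phi$ is strictly increasing in $z$ where it is finite, we conclude that $\kappa^2\lambda^4\rho(\mu/\lambda)\le a$.
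\end{proof}

\section{Applications to lattice trees and random maps}

Let $\mathbb G_N$ be the graph with vertex set $\Z\times\{1,\dots,N\}$, in which two distinct vertices are adjacent when their first coordinates differ by at most one. Let $t_n$ be the number of subtrees of $\mathbb G_N$ that have $n$ vertices and contain $(0,1)$.

\begin{corollary}\label{corLT}
For every $N\ge2$, we have $t_n\sim C_N\,n\,\tau_N^n$. The number of distinct first coordinates in a uniform such tree is $v_Nn$, up to Gaussian fluctuations of order $\sqrt n$. As $N\to\infty$,
\[
\tau_N=3eN\Big(1-(a_*+o(1))\,(3/4)^{2/7}N^{-4/7}\Big),\qquad v_N\sim b_*\,72^{-1/7}N^{-3/7}.
\]
\end{corollary}

\begin{proof}
Root the subtree at $(0,1)$, order the children of each vertex, and keep only the first coordinates. If the vertex $u$ has $k_u$ children, there are $\prod_uk_u!$ orderings. A labelled plane tree with $n$ vertices arises from exactly $N^{n-1}\prod_x\omega(n_x)$ ordered subtrees, where $\omega$ is the hard weight. Its probability under $\Pi$ is $e^{-n}3^{-(n-1)}/\prod_uk_u!$. Hence $t_n=e^n(3N)^{n-1}Z_n$, and a uniform subtree projects to $Q_n$. We apply Theorems~\ref{thmA} and~\ref{thmB} with $\kappa=3$ and $\beta=1/(2N)$.
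\end{proof}

Consider now a rooted planar quadrangulation with $n-1$ faces and a marked vertex. Let $s_j$ be the number of vertices at distance $j$ from the marked vertex. The \emph{radius} is the largest $j$ with $s_j>0$.

\begin{corollary}\label{corQ}
Sample such a quadrangulation with probability proportional to $\exp(-\beta\sum_js_j(s_j-1))$. Its radius is $v(\beta)n$, up to Gaussian fluctuations of order $\sqrt n$, and $v(\beta)\sim b_*\,18^{-1/7}\beta^{3/7}$ as $\beta\to0$.
\end{corollary}

\begin{proof}
The Schaeffer bijection \cite{CS} maps these quadrangulations two-to-one onto the labelled plane trees with $n$ vertices, in such a way that $s_j=n_{x_-+j-1}$ for $j\ge1$. In particular, the radius equals $R$. When $\xi(k)=2^{-k-1}$ and the increments are independent and uniform on $\{-1,0,1\}$, all these trees have the same probability under $\Pi$. The image measure is therefore $Q_n$, and we conclude with $\kappa^2=18$.
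\end{proof}

\end{document}
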